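\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathbb{K}}
\DeclareMathOperator{\nul}{null}
\DeclareMathOperator{\defi}{def}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\wt}{wt}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{Explicit Maximally Recoverable Array Codes\\ for Linear and Grid-Like Topologies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The topology of an erasure code prescribes the form of its parity checks and leaves the coefficients open. A code is maximally recoverable if it corrects every erasure pattern that some choice of coefficients corrects. Random coefficients from an exponentially large field give such codes. No deterministic polynomial time construction has been known for generalized pyramid codes or for product codes with unrestricted parameters.

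We give such a construction for array codes, whose symbols are vectors of polynomial length over a fixed finite field. It covers every topology whose coefficients depend linearly on free parameters, and every grid-like topology with any number of column, row and global checks. Our codes have no extra redundancy. They correct every pattern that is corrected by any scalar or array code of the same topology and characteristic, whatever its symbol size.

It follows that the patterns correctable by array codes in these topologies can be recognized in polynomial time, and that exact multilinear representations of gammoids can be computed in polynomial time.
\end{abstract}

\section{Introduction}

A storage system that protects its data with an erasure code has two competing goals. The repair of one lost packet should involve few nodes, and so some parity checks must have small support. The system should also survive as many simultaneous failures as it can. The first goal fixes the shape of the parity checks, known as the \emph{topology} of the code. The second is a matter of choosing the coefficients.

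Suppose that a bipartite graph prescribes the information symbols on which each parity may depend. Huang, Chen and Li~\cite{HCL} showed that a single choice of coefficients then corrects all erasure patterns that satisfy Hall's condition, and no code can correct more. These \emph{generalized pyramid codes} were studied further by Gopalan, Huang, Simitci and Yekhanin~\cite{GHSY}. They are the first examples of \emph{maximally recoverable} (MR) codes, a notion later extended to other topologies, most notably to product codes with additional global checks~\cite{GHJY,GHKSWY}.

MR codes exist by a counting argument. There are at most $2^n$ patterns, and each correctable one rules out only a hypersurface of coefficients. Hence random coefficients with $O(n)$ bits work. This argument gives no efficient way to find a code with certainty, or to verify one. Explicit constructions are available when the local groups are disjoint. For a general bipartite graph, the task is to represent a transversal matroid in deterministic polynomial time, which is a well known open problem~\cite{Marx,KK}. For product codes even the set of correctable patterns has no known efficient description~\cite{BG}.

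Stored packets are long strings, so a coefficient need not be a scalar. In an \emph{array code} each symbol is a vector and each coefficient is a square matrix. We show that in this setting the construction problem has a uniform solution.

\subsection{Our results}

Fix a finite field $\F$, for instance $\F_2$. All our constructions are deterministic and take polynomial time. In particular, symbols consist of polynomially many elements of $\F$.

Our first result (Theorem~\ref{thm:linear}) concerns topologies in which every entry of the parity check matrix is an affine-linear form in some free parameters. This includes arbitrary support constraints, prescribed local codes, and coefficients that are required to repeat. We construct an array code that corrects every pattern corrected by any scalar or array code of the topology. A Hall-type condition on subspaces describes these patterns. As special cases we obtain generalized pyramid array codes for every support graph, and exact multilinear representations of gammoids.

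Our main result (Theorem~\ref{thm:grid}) concerns the grid-like topologies $T_{m\times n}(a,b,h)$ of~\cite{GHKSWY}. Here the symbols form an $m\times n$ table with $a$ checks on each column, $b$ checks on each row, and $h$ global checks. For all values of the five parameters we construct a code of dimension exactly $(m-a)(n-b)-h$ symbols. It corrects every pattern that any scalar code of this topology in the same characteristic corrects. It also corrects every pattern that any array code of the topology corrects, however long the symbols of that code are. The construction does not need a description of these patterns. Instead it supplies a polynomial time test for them.

Both results come from one statement (Theorem~\ref{thm:sub}). There is an explicit tuple of matrices that, substituted for the variables of any small linear matrix over a suitable division ring, gives \emph{exactly} the largest rank that any matrix substitution can give.

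We fall short of the scalar problem. Our coefficients do not commute, and we do not obtain scalar MR codes or a test for scalar correctability. Also, the polynomial that bounds our symbol size has large degree, so the construction is not practical as it stands.

\subsection{Related work}

Three lines of work are relevant.

\smallskip
\emph{Scalar MR codes.} For disjoint local groups see~\cite{GHJY,MPK,GG}, and for a survey see~\cite{BG}. Transversal matroids and gammoids have deterministic representations in quasi-polynomial time~\cite{LMPSZ,GLMPSZ}. For product codes, the explicit constructions we are aware of, such as~\cite{BDG}, have polynomial size only when some parameters are bounded. Holzbaur, Puchinger, Yaakobi and Wachter-Zeh~\cite{HPYW} showed how to add global checks to a product code by means of a Gabidulin code. We use their method in section~\ref{sec:grid}.

\smallskip
\emph{Subspace designs.} Chatterjee, Ghosh, Gurjar, Raj and Thierauf~\cite{CGGRT} used the subspace designs of Guruswami and Kopparty~\cite{GK} to place bipartite matching and noncommutative rank in NC; see also~\cite{KS}. Koana and Kumabe~\cite{KK} turned this into representations of gammoids with a small additive error in the rank. In coding terms, their parity symbols are slightly longer than their information symbols. Brakensiek, Chen, Dhar and Zhang~\cite{BCDZ} applied subspace designs to product codes, and gave a test for scalar correctability that is conditional on a conjecture of Mason. These are the closest works to ours. The approximate statement in section~\ref{sec:approx} is a version of their idea, phrased through dimension expanders as in~\cite{FG,GRX}. What we add is the removal of the error, the extension to coefficients in a division ring, and the resulting optimality among all array product codes.

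\smallskip
\emph{Noncommutative rank.} The Hall-type condition that we use is the shrunk subspace criterion of Fortin and Reutenauer~\cite{FR}. Rounding a rank up by passing to a cyclic division algebra is an idea of Ivanyos, Qiao and Subrahmanyam~\cite{IQS}, and it was used for hitting sets in~\cite{ACM1}. Section~\ref{sec:exact} is an elementary form of it. Arvind, Chatterjee and Mukhopadhyay~\cite{ACM2} gave a white-box singularity test for a constant number of mutually commuting sets of matrix variables. Our Corollary~\ref{cor:test} is close to that result. A code, however, needs one substitution that serves exponentially many matrices at once.

\subsection{Organization}

Section~\ref{sec:prelim} contains definitions. In section~\ref{sec:approx} we build a substitution whose kernel is always smaller than one symbol. In section~\ref{sec:exact} we remove this kernel and prove the substitution theorem. Section~\ref{sec:linear} treats linear topologies and generalized pyramid codes, and section~\ref{sec:grid} treats grid-like topologies.

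\section{Preliminaries}\label{sec:prelim}

We use the following notation.
\begin{itemize}
\item $\F$ is a fixed finite field and $\Fb$ is its algebraic closure.
\item $\nul(M)$ is the dimension of the kernel of a matrix $M$.
\item $M_E$ is the submatrix of $M$ formed by the columns in a set $E$.
\item Polynomials over a division ring are in a central variable $u$.
\end{itemize}
Over a division ring, matrices act on columns and scalars act on the right. Thus kernels and images are right subspaces. The rank of a matrix is the dimension of its right column space and also of its left row space. If $BC=0$, then $\rank B+\rank C$ is at most the number of columns of $B$.

\begin{definition}
A \emph{pencil of size $N$} is a matrix $L=A_0+x_1A_1+\dots+x_{N-1}A_{N-1}$ with at most $N$ rows and at most $N$ columns. For a tuple $X$ of $s\times s$ matrices we put
$$L(X)=A_0\otimes I_s+\sum_{j\geq1}A_j\otimes X_j.$$
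\end{definition}

\begin{definition}
A \emph{linear topology} of length $n$ is a pencil $H$ over $\F$ with $n$ columns. An \emph{instantiation} of $H$ is a tuple $X$ of $s\times s$ matrices over a finite field $\K\supseteq\F$, for some $s\geq1$. It defines the code $\ker H(X)\subseteq(\K^s)^n$. The instantiation is \emph{scalar} if $s=1$. It \emph{corrects} a set $E$ of erased symbols if $\nul H_E(X)=0$.
\end{definition}

For product codes we need pencils whose coefficients lie in a division ring. A reader interested only in section~\ref{sec:linear} may take $D=\F$ throughout.

\begin{definition}
A division ring $D$ with $\F$ in its center is \emph{admissible} if $D_\E=D\otimes_\F\E$ is a division ring for every finite extension $\E$ of $\F$. We write $\overline D=D\otimes_\F\Fb$, which is then also a division ring. The \emph{deficiency} of a pencil $L$ over $D$ with $k$ columns is
$$\defi(L)=\max_U\Big(\dim U-\dim\sum_{j\geq0}A_jU\Big),$$
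where $U$ ranges over the subspaces of $\overline D^{\,k}$, including zero.
\end{definition}

Ranks do not change when we pass from $D$ to $D_\E$ or $\overline D$. Since $L(X)$ maps $U\otimes\Fb^s$ into $(\sum_jA_jU)\otimes\Fb^s$, we have the following.

\begin{fact}\label{fact:lower}
For every tuple $X$ of $s\times s$ matrices over $\Fb$, $\ \nul L(X)\geq s\cdot\defi(L)$.
\end{fact}

The field $\F$ and rational function fields over $\F$ are admissible. Our other example is the generic division algebra.

\begin{fact}\label{fact:generic}
Let $G_1,\dots,G_\mu$, $\mu\geq2$, be $s\times s$ matrices whose entries are independent indeterminates $g$. There is an admissible division ring $D\subseteq\F(g)^{s\times s}$ that contains $I_s$ and all the $G_j$.
\end{fact}

Indeed, by a theorem of Amitsur the $G_j$ generate a domain over every field. Inverting the nonzero central elements of this domain gives a division algebra $D$ of finite dimension over its center (see~\cite[chapter 3]{Rowen}). The ring $D_\E$ is a central localization of the corresponding domain over $\E$. It is therefore a domain of finite dimension over a field, and so a division ring.

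Finally, we use the fact that an extension of degree $d$ of a finite field of fixed characteristic can be constructed deterministically in time polynomial in $d$ and in the degree of the ground field~\cite{Shoup}.

\section{Approximate Substitutions}\label{sec:approx}

We begin with a way to count roots that does not use determinants.

\begin{lemma}\label{lem:roots}
Let $\Delta$ be a division ring. Let $M(u)$ be a matrix over $\Delta[u]$ with $\rho$ rows and entries of degree at most $d$. Suppose that $M(u)v\neq0$ for every nonzero polynomial vector $v$. Then for distinct central elements $\theta_1,\dots,\theta_\ell$,
$$\sum_i\nul M(\theta_i)\leq\rho d.$$
\end{lemma}
\begin{proof}
If $v_i\in\ker M(\theta_i)$, then $M(u)v_i/(u-\theta_i)$ is a polynomial vector of degree less than $d$. Consider the linear map
$$(v_1,\dots,v_\ell)\mapsto\sum_i\frac{M(u)v_i}{u-\theta_i}.$$
Its values lie in a space of dimension $\rho d$. If a value is zero, then $M(u)$ annihilates the vector $\sum_iv_i\prod_{l\neq i}(u-\theta_l)$, so this vector is zero. Evaluating it at $\theta_i$ gives $v_i=0$. Hence the map is injective.
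\end{proof}

Fix $N\geq1$ and set
$$s_0=N(N+1),\qquad t=2s_0^2.$$
Let $Q$ be the least power of $|\F|$ exceeding $(N+2)t$, and let $\omega$ generate $\F_Q^*$. The sets
$$P_j=\{\omega^{jt},\omega^{jt+1},\dots,\omega^{jt+t-1}\},\qquad 0\leq j\leq N+1,$$
are disjoint. For the rest of the section, $\Delta$ is any division ring with $\F_Q$ in its center. For fields, the next lemma is due to Guruswami and Kopparty~\cite{GK}.

\begin{lemma}\label{lem:design}
Let $W$ be a left or right subspace of dimension $s$, $1\leq s\leq t$, consisting of polynomials over $\Delta$ of degree less than $d\leq2t$. Let $W_j$ consist of the members of $W$ that vanish on $P_j$. Then
$$(t-s+1)\sum_{j=0}^{N+1}\dim W_j\leq s(d-1).$$
\end{lemma}
\begin{proof}
By passing to the opposite ring we may assume that $W$ is a right subspace. Choose a basis $f_1,\dots,f_s$ whose lowest order terms are $u^{e_1},\dots,u^{e_s}$, with distinct $e_k$. Let $M(u)$ be the $s\times s$ matrix with entries $f_k(\omega^iu)$, for $0\leq i<s$. Then
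$$M(u)=\big(V+uM'(u)\big)\diag(u^{e_1},\dots,u^{e_s}),$$
where $M'$ is a polynomial matrix and $V=(\omega^{ie_k})$ is an invertible Vandermonde matrix. Looking at lowest order terms, we see that $M(u)$ annihilates no nonzero polynomial vector.

If $\sum_kf_kc_k\in W_j$, then $M(\theta)c=0$ for each of the $t-s+1$ points $\theta=\omega^{jt},\dots,\omega^{jt+t-s}$. It remains to apply Lemma~\ref{lem:roots}.
\end{proof}

We now define the substitution. A polynomial of degree less than $2t$ is determined by its values on any two of the sets $P_j$. For vectors $y,z$ of length $t$, let $[y,z]$ be the polynomial of degree less than $2t$ with values $y$ on $P_N$ and values $z$ on $P_{N+1}$. For $0\leq j<N$, let $Y_j\in\F_Q^{t\times t}$ be the matrix defined by the condition that
\begin{equation}\label{eq:Y}
[y,Y_jy]\text{ vanishes on }P_j\text{ for all }y.
\end{equation}
These matrices expand small subspaces almost as much as $N$ matrices can.

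\begin{lemma}\label{lem:expand}
There is a system of at most $(N+1)(2s_0-2)$ homogeneous linear equations over $\F_Q$ with the following property. If $V\subseteq\Delta^t$ is a left subspace with $1\leq\dim V\leq N$ whose members satisfy the system, then
$$\dim\sum_{j=0}^{N-1}Y_jV>(N-1)\dim V.$$
\end{lemma}
\begin{proof}
Let $d=2t-2s_0+2$. The system says that the $N+1$ polynomials $[y,0]$ and $[0,Y_jy]$ have degree less than $d$.

Put $Z=\sum_jY_jV$ and $W=\{[y,z]:y\in V,\ z\in Z\}$. The members of $W$ have degree less than $d$, and its dimension is $s=\dim V+\dim Z\leq s_0$. By Lemma~\ref{lem:design},
$$\sum_j\dim W_j\leq\frac{s(2t-2s_0+1)}{t-s+1}<2s.$$
On the other hand, $\dim W_N=\dim Z$ and $\dim W_{N+1}=\dim V$. By~(\ref{eq:Y}), $\dim W_j\geq\dim V$ for each $j<N$. Hence $s+N\dim V<2s$, which is the claim.
\end{proof}

For the moment we substitute a matrix for the constant term as well. We write $L[Y]=\sum_{j\geq0}A_j\otimes Y_j$.

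\begin{theorem}\label{thm:approx}
Let $L$ be a pencil of size $N$ over $\Delta$ such that $\dim\sum_jA_jU\geq\dim U$ for every subspace $U$. Then $\nul L[Y]<t$.
\end{theorem}
\begin{proof}
Let $L$ have $k$ columns. We regard the domain of $L[Y]$ as the space of $k\times t$ matrices $v$, so that $L[Y]v=\sum_jA_jvY_j^{\top}$.

Suppose that $\nul L[Y]\geq t$. Requiring every row of $v$ to satisfy the system of Lemma~\ref{lem:expand} imposes at most $N(N+1)(2s_0-2)<t$ linear conditions. So some nonzero $v$ in the kernel meets them. Let $s$ be the rank of $v$. Write $v=BC$, where the $s$ columns of $B$ are a basis of the column space $U$ of $v$, and the $s$ rows of $C$ are a basis of its row space $V$. Then
$$\big(A_0B\ \cdots\ A_{N-1}B\big)\begin{pmatrix}CY_0^\top\\ \vdots\\ CY_{N-1}^\top\end{pmatrix}=0.$$
The left factor has $Ns$ columns and has rank $\dim\sum_jA_jU\geq s$. The right factor has rank $\dim\sum_jY_jV>(N-1)s$. The two ranks add up to more than $Ns$, a contradiction.
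\end{proof}

\section{The Substitution Theorem}\label{sec:exact}

Theorem~\ref{thm:approx} leaves less than one symbol's worth of erased data undetermined. In this section we deform the matrices $Y_j$ so that a nonzero kernel would have to be at least as large as a whole symbol.

\begin{theorem}\label{thm:sub}
Given $N$, one can construct in deterministic time $N^{O(1)}$ an integer $T=N^{O(1)}$ and matrices $X_1,\dots,X_{N-1}\in\F^{T\times T}$ such that
$$\nul L(X)=T\cdot\defi(L)$$
for every pencil $L$ of size $N$ over every admissible division ring.
\end{theorem}

We keep the notation of section~\ref{sec:approx}. Let $K$ be the extension of $\F_Q$ of degree $t$, and let $\sigma(c)=c^Q$. Rows and columns of $t\times t$ matrices are indexed by $0,\dots,t-1$. Let $\Pi(u)$ be the matrix with
$$\Pi(u)e_i=e_{i+1}\quad(i<t-1),\qquad\Pi(u)e_{t-1}=ue_0.$$

Fix a basis $b_0,\dots,b_{t-1}$ of $K$ over $\F_Q$, and let $R=(\sigma^ib_k)_{i,k}$ be its Moore matrix, which is invertible. Applying $\sigma$ to $R$ shifts its rows cyclically, and $\sigma$ fixes $Y_j$. Hence the matrix $RY_jR^{-1}$ has the property that its entry $(i+1,i'+1)$ is $\sigma$ of its entry $(i,i')$, with indices taken modulo $t$. In other words,
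$$RY_jR^{-1}=\sum_{l=0}^{t-1}\Lambda_{jl}\,\Pi(1)^l,\qquad\Lambda_{jl}=\diag(c_{jl},\sigma c_{jl},\dots,\sigma^{t-1}c_{jl}),$$
for some $c_{jl}\in K$. We define
$$\widehat Y_j(u)=\sum_{l=0}^{t-1}\Lambda_{jl}\,\Pi(u)^l.$$
This is the matrix $RY_jR^{-1}$ with the entries above the diagonal multiplied by $u$. Since $\Lambda_{jl}\Pi(u)=\Pi(u)\sigma(\Lambda_{jl})$, we have
\begin{equation}\label{eq:commute}
\widehat Y_j(u)\,\Pi(u)=\Pi(u)\,\sigma\big(\widehat Y_j(u)\big).
\end{equation}

\begin{lemma}\label{lem:twist}
Let $L$ be a pencil of size $N$ and deficiency zero over an admissible division ring $D$. Then $M(u)=L[\widehat Y(u)]$ annihilates no nonzero vector over $D_K[u]$.
\end{lemma}
\begin{proof}
The matrix $M(1)$ is obtained from $L[Y]$ by a change of bases. So Theorem~\ref{thm:approx}, applied with $\Delta=D_K$, gives $\nul M(1)<t$.

Extend $\sigma$ to $D_K[u]$ so that it fixes $D$ and $u$. Write a vector in the domain of $M(u)$ as $v=(v_0,\dots,v_{t-1})$, where each $v_i$ has one entry for each column of $L$. Define
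$$\phi(v)=(u\,\sigma v_{t-1},\ \sigma v_0,\ \dots,\ \sigma v_{t-2}).$$
The coefficients of $L$ are fixed by $\sigma$. Together with~(\ref{eq:commute}) this gives $M\phi=\phi M$, where $\phi$ acts on the target by the same formula. Thus $\phi$ preserves the kernel of $M(u)$.

For $v\neq0$ let $\wt(v)=\max_i(t\deg v_i+i)$, the maximum being taken over the nonzero $v_i$. Applying $\phi$ raises the weight by exactly $1$. Multiplying by $u-1$ raises it by exactly $t$.

Suppose that the kernel of $M(u)$ is nonzero, and let $v$ be a nonzero member of least weight. The vectors $v,\phi v,\dots,\phi^{t-1}v$ lie in the kernel, so their values at $u=1$ lie in $\ker M(1)$. As $\nul M(1)<t$, there are $c_l\in D_K$, not all zero, such that
$$w=\sum_{l=0}^{t-1}\phi^l(v)\,c_l$$
vanishes at $u=1$. The nonzero terms of this sum have distinct weights, so $w\neq0$ and $\wt(w)\leq\wt(v)+t-1$. Then $w/(u-1)$ is a nonzero member of the kernel whose weight is less than $\wt(v)$. This contradicts the choice of $v$.
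\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
The inequality $\nul L(X)\geq T\defi(L)$ is Fact~\ref{fact:lower}. We prove the opposite inequality in two steps.

{\bf Step 1: deficiency zero.} Let $\E=K(\gamma)$ be an extension of $K$ of degree $Nt+1$. Let $L$ and $M(u)$ be as in Lemma~\ref{lem:twist}. Since $D_\E[u]$ is free over $D_K[u]$, the matrix $M(u)$ annihilates no nonzero vector over $D_\E[u]$ either. It has at most $Nt$ rows and degree at most one.

The automorphisms of $\E$ over $K$ fix the coefficients of $M(u)$. Hence $M$ has the same nullity at all $Nt+1$ conjugates of $\gamma$. By Lemma~\ref{lem:roots} these nullities add up to at most $Nt$. Therefore $\nul M(\gamma)=0$.

Regard $\widehat Y_j(\gamma)$ as an $\F$-linear map of $\E^t$. This gives matrices $X'_0,\dots,X'_{N-1}$ over $\F$ of size
$$T=t\,[\E:\F]=O(N^{13}\log N),$$
and $L[X']$ is the same map as $M(\gamma)$. So $L[X']$ is injective. Taking for $L$ the $1\times1$ pencil with $A_0=1$ and all other $A_j=0$ shows that $X'_0$ is invertible. Put $X_j=(X'_0)^{-1}X'_j$. Then $L(X)=(I\otimes X'_0)^{-1}L[X']$ is injective as well.

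Every step of this construction is linear algebra over a finite field of polynomial degree. None of it depends on $L$ or $D$.

{\bf Step 2: any deficiency.} Carry out Step 1 with $2N^2$ in place of $N$, and keep the first $N-1$ matrices. Let $L$ have size $N$ and deficiency $\delta\leq N$. Append $\delta$ rows to $L$, filled with distinct new variables. The resulting pencil $L^+$ has size $2N^2$.

For every nonzero $U$ the new rows increase $\dim\sum_jA_jU$ by $\delta$. So $\defi(L^+)=0$, and by Step 1 the substitution makes $L^+$ injective. Thus the $\delta T$ appended rows are injective on $\ker L(X)$, and $\nul L(X)\leq\delta T$.
\end{proof}

\section{Linear Topologies}\label{sec:linear}

\begin{theorem}\label{thm:linear}
Let $H$ be a linear topology of size $N$, and let $X$ be the tuple of Theorem~\ref{thm:sub}. For every set $E$ of symbols the following are equivalent.
\begin{enumerate}
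\item The instantiation $X$ corrects $E$.
\item Some instantiation of $H$, scalar or not, corrects $E$.
\item $\defi(H_E)=0$.
\end{enumerate}
\end{theorem}
\begin{proof}
The first statement implies the second. The second implies the third by Fact~\ref{fact:lower}. The third implies the first by Theorem~\ref{thm:sub}.
\end{proof}

The tuple $X$ depends only on $N$. So one table of coefficients serves all topologies of a given size.

\subsection{Generalized pyramid codes}

Let $G$ be a bipartite graph between $k$ information symbols and $h$ parity symbols, and let $\Gamma(j)$ be the neighborhood of parity $j$. An erasure pattern satisfies \emph{Hall's condition} if the erased information symbols can be matched in $G$ to surviving parities. A counting argument shows that no systematic code with these supports and with symbols of equal size, linear or not, corrects any other pattern.

\begin{corollary}
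Given $G$, one can construct in deterministic polynomial time square matrices $X_{ij}$ over $\F$ such that the systematic code with parities
$$p_j=\sum_{i\in\Gamma(j)}X_{ij}c_i$$
corrects every pattern that satisfies Hall's condition.
\end{corollary}
\begin{proof}
The equations $p_j=\sum_{i\in\Gamma(j)}x_{ij}c_i$ form a linear topology. Given a pattern and a matching as in Hall's condition, set $x_{ij}=1$ on the matching and $x_{ij}=0$ elsewhere. This scalar instantiation corrects the pattern, so Theorem~\ref{thm:linear} applies.
\end{proof}

A \emph{multilinear representation} of a matroid is a matrix with $T$ columns for each element, in which the columns of every set $S$ have rank exactly $T\cdot\rank(S)$. The next corollary removes the additive error from the representations of~\cite{KK}.

\begin{corollary}
Given a presentation of a transversal matroid or a gammoid, one can compute a multilinear representation of it over $\F$ in deterministic polynomial time.
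\end{corollary}
\begin{proof}
For a transversal matroid, let $L$ be the biadjacency matrix of the presentation with a distinct variable on each edge. Its columns are the elements of the matroid.

Substituting the indicator of a maximum matching of $S$ and using Fact~\ref{fact:lower} gives $\defi(L_S)\leq|S|-\rank(S)$. By Hall's theorem some $S'\subseteq S$ has only $|S'|-|S|+\rank(S)$ neighbors, and the coordinate subspace on $S'$ gives the opposite inequality. Theorem~\ref{thm:sub} now shows that $L(X)$ is a multilinear representation.

A matrix whose rows span $\ker L(X)$ represents the dual matroid, by the rank formula for duals. Every gammoid is a restriction of the dual of a transversal matroid, whose presentation can be read off from the directed graph~\cite{IP}.
\end{proof}

\subsection{Beyond scalar codes}

When coefficients repeat, the code of Theorem~\ref{thm:linear} can correct strictly more than a scalar MR code does. The standard example separating commutative from noncommutative rank shows this. Let
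$$H=\begin{pmatrix}0&x&y&1&0&0\\-x&0&z&0&1&0\\-y&-z&0&0&0&1\end{pmatrix},$$
and let $E$ consist of the first three symbols. An alternating matrix of odd size is singular, so no scalar instantiation corrects $E$. However, the coefficient matrices of $H_E$ map a nonzero vector onto a spanning set of its orthogonal plane. They therefore map any subspace of dimension at least two onto a spanning set of the whole space. Thus $\defi(H_E)=0$, and our code corrects $E$ with the same redundancy.

\section{Grid-Like Topologies}\label{sec:grid}

Let $a<m$, $b<n$ and $h\leq(m-a)(n-b)$. In the topology $T_{m\times n}(a,b,h)$ the symbols $c_{ij}$ form an $m\times n$ table. They are subject to the \emph{local} checks
\begin{equation}\label{eq:local}
\sum_{i=1}^m x_{li}\,c_{ij}=0\quad(l\leq a,\ j\leq n),\qquad\sum_{j=1}^n y_{lj}\,c_{ij}=0\quad(l\leq b,\ i\leq m),
\end{equation}
and to $h$ further \emph{global} checks with arbitrary coefficients.

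Theorem~\ref{thm:linear} is not enough here. In a scalar code the column and row checks satisfy $ab$ linear relations, because the $x$'s commute with the $y$'s. An unrestricted matrix substitution can destroy these relations and so reduce the rate. The right notion is a tensor product of two array codes.

\begin{definition}
An \emph{instantiation} of $T_{m\times n}(a,b,h)$ has symbols in $\K^s\otimes\K^{s'}$, for some $s,s'\geq1$ and a finite field $\K\supseteq\F$. Each $x$-variable is replaced by an operator $X\otimes I_{s'}$, and each $y$-variable by an operator $I_s\otimes Y$. The global checks are $hss'$ arbitrary linear equations over $\K$.
\end{definition}

For $s=s'=1$ this is the definition of~\cite{GHKSWY}. In general, the solutions of~(\ref{eq:local}) form the tensor product of a code of dimension at least $(m-a)s$ with a code of dimension at least $(n-b)s'$. So every instantiation has dimension at least $(m-a)(n-b)-h$ symbols.

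\subsection{Two commuting substitutions}

Let $L=A_0+\sum_ix_iA_i+\sum_jy_jB_j$ be a pencil over $\F$ in two sets of variables. For tuples $X$ and $Y$ of matrices of sizes $s$ and $s'$, put
\begin{align*}
L(X,Y)&=A_0\otimes I_s\otimes I_{s'}+\sum_iA_i\otimes X_i\otimes I_{s'}+\sum_jB_j\otimes I_s\otimes Y_j,\\
\nu_L(X,Y)&=\frac{\nul L(X,Y)}{ss'}.
\end{align*}

\begin{theorem}\label{thm:two}
Given $N$, one can construct in deterministic time $N^{O(1)}$ tuples $X,Y$ of matrices over $\F$ with the following property. For every pencil $L$ of size $N$ as above, and all tuples $X',Y'$ of matrices of any sizes over $\Fb$,
$$\nu_L(X,Y)\leq\nu_L(X',Y').$$
\end{theorem}
\begin{proof}
Let $X$, of size $T_1$, be given by Theorem~\ref{thm:sub} for the parameter $N$. Let $Y$, of size $T_2$, be given by the same theorem for the parameter $NT_1$.

Fix $L$, and fix $X'$ and $Y'$ of sizes $s$ and $s'$. Let $G$ be a tuple of generic $s'\times s'$ matrices, one for each $y$-variable, with dummy members added if there are fewer than two. Let $D$ be the division ring of Fact~\ref{fact:generic}. Then
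$$L^*=\Big(A_0+\sum_jG_jB_j\Big)+\sum_ix_iA_i$$
is a pencil of size $N$ over $D$. Let $\delta$ be its deficiency. The number of columns of $L^*$ does not depend on $s'$. This is what allows $X$ to be chosen without knowing $s'$.

A matrix over $\overline D$ can be reduced to diagonal form by invertible row and column operations. So if we write out its entries as $s'\times s'$ matrices over $\Fb(g)$, its nullity is multiplied by exactly $s'$. Applied to $L^*(X')$ and $L^*(X)$, this turns Fact~\ref{fact:lower} and Theorem~\ref{thm:sub} into
$$\nu_L(X',G)\geq\delta\qquad\text{and}\qquad\nu_L(X,G)=\delta.$$
Specializing the indeterminates $g$ cannot decrease a nullity. Hence $\nu_L(X',Y')\geq\delta$.

Since $\Fb$ is infinite, some specialization $Y''$ of $G$ over $\Fb$ has $\nu_L(X,Y'')=\delta$. Now consider the pencil
$$L^{**}=\Big(A_0\otimes I_{T_1}+\sum_iA_i\otimes X_i\Big)+\sum_jy_j(B_j\otimes I_{T_1})$$
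of size $NT_1$ over $\F$. We have $\nul L^{**}(Y'')=T_1s'\delta$, so Fact~\ref{fact:lower} gives $\defi(L^{**})\leq T_1\delta$. By Theorem~\ref{thm:sub}, $\nul L^{**}(Y)\leq T_1T_2\delta$. Therefore
$$\nu_L(X,Y)\leq\delta\leq\nu_L(X',Y').\qedhere$$
\end{proof}

\subsection{The construction}

\begin{theorem}\label{thm:grid}
Given $m,n,a,b,h$, one can construct in deterministic time $(mn)^{O(1)}$ an instantiation of $T_{m\times n}(a,b,h)$ that corrects every erasure pattern corrected by any instantiation. Its symbols consist of $(mn)^{O(1)}$ elements of $\F$, and its dimension is exactly $(m-a)(n-b)-h$ symbols.
\end{theorem}
\begin{proof}
Let $H$ be the pencil formed by the local checks~(\ref{eq:local}). Its size is polynomial in $mn$. Take $X,Y$ from Theorem~\ref{thm:two} for this size, and let $T$ be the product of their sizes.

Let $\K$ be the extension of $\F$ of degree $d=mnT$, with basis $\theta_1,\dots,\theta_d$. Our symbols lie in $\K^T$, so a table is a vector $c\in\K^d$. The local checks are $H(X,Y)c=0$. Following~\cite{HPYW}, the global checks are
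\begin{equation}\label{eq:global}
\sum_{l=1}^d\theta_l^{\,|\F|^i}c_l=0,\qquad0\leq i<hT.
\end{equation}

Suppose that some instantiation, with local coefficients $X'$ and $Y'$, corrects a pattern $E$. Its global checks are then injective on $\ker H_E(X',Y')$, so $\nu_{H_E}(X',Y')\leq h$. By Theorem~\ref{thm:two}, the tables that are supported on $E$ and satisfy our local checks form a space of dimension $\kappa\leq hT$.

The local checks have coefficients in $\F$, so this space has a basis $w_1,\dots,w_\kappa\in\F^d$. The elements $\eta_k=\sum_l\theta_l\,w_k(l)$ of $\K$ are linearly independent over $\F$. In the basis $w_k$, the checks~(\ref{eq:global}) have the matrix $\big(\eta_k^{\,|\F|^i}\big)$. This is a Moore matrix with at least $\kappa$ rows, so it has rank $\kappa$. Hence no nonzero codeword is supported on $E$.

It remains to bound the dimension from above. Consider the scalar instantiation whose checks set to zero the first $a$ rows, the first $b$ columns, and $h$ further entries. It corrects the pattern formed by these positions, so our code does too. Only $(m-a)(n-b)-h$ symbols survive this pattern, and they determine the codeword.
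\end{proof}

\begin{corollary}\label{cor:test}
One can decide in deterministic time $(mn)^{O(1)}$ whether a given erasure pattern is corrected by some instantiation of $T_{m\times n}(a,b,h)$.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:grid} it suffices to test one code, which is a rank computation.
\end{proof}

The corollary concerns array instantiations. The patterns it accepts include all those that scalar codes of the same characteristic correct, but we do not claim that the two families coincide.

\end{document}
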